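\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\supp}{supp}

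\title[Optimal mixing of low-temperature cluster dynamics]{Optimal mixing of low-temperature Swendsen--Wang and random-cluster dynamics on supercritical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Swendsen--Wang dynamics and the random-cluster Glauber dynamics are the standard Markov chains for sampling from the ferromagnetic Potts model at low temperatures. Blanca and Gheissari proved that they mix in polynomial time on bounded-degree graphs with a strongly supercritical percolation phase, provided that the graph has stretched-exponential volume growth or is locally treelike.

We remove the geometric hypotheses, weaken the percolation hypothesis, and find the order of both mixing times. Let $G$ have $n$ vertices and $m$ edges, and suppose only that, in independent edge-percolation at some fixed parameter below one, every vertex has a fixed positive probability of lying in a cluster of linear size. Then, at all temperatures below a constant, the Swendsen--Wang dynamics mixes in $O(\log n)$ steps and the random-cluster Glauber dynamics mixes in $\Theta(m\log n)$ steps. The first bound is sharp on every such graph of bounded degree. It improves the earlier $O(n^2\log n)$ and $O(n^{2+\epsilon})$ bounds, and it comes from a dimension-free contraction of relative entropy.
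\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a connected simple graph with $n$ vertices and $m\ge2$ edges. The ferromagnetic Potts model with $q\ge2$ colors and inverse temperature $\beta>0$ gives a coloring $\sigma\in\Z_q^V$ the probability
\[
\mu(\sigma)\ \propto\ \exp\big(\beta\,\#\{uv\in E:\sigma(u)=\sigma(v)\}\big)\,.
\]
Put $p=1-\ee^{-\beta}$. The associated random-cluster (FK) measure gives a set $\omega\subset E$ of \emph{open} edges a probability proportional to $p^{|\omega|}(1-p)^{m-|\omega|}q^{\kappa(\omega)}$, where $\kappa(\omega)$ counts the components of $(V,\omega)$. It makes sense for every real $q\ge1$.

We study two Markov chains built on the coupling~\cite{ES88} between these measures. One step of the \emph{Swendsen--Wang (SW) dynamics} has two stages:
\begin{enumerate}
\item open each monochromatic edge independently with probability $p$, and close all other edges;
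\item give the resulting components independent uniform colors.
\end{enumerate}
One step of the \emph{FK dynamics} picks a uniform edge and resamples its state from the random-cluster measure, conditionally on all other edges. The mixing time $\tmix$ of a chain is the first step at which its total-variation distance from equilibrium is at most $1/4$ from every initial state.

For $q=2$ both chains mix in polynomial time on all graphs~\cite{GuoJ18}. For $q\ge3$ the sampling problem is \#BIS-hard~\cite{GJ12,GSVY16}, and there are bounded-degree graphs on which both chains are exponentially slow at values of $p$ arbitrarily close to $1$ \cite[Theorem 1.8]{BG25}. Fast mixing at low temperatures therefore needs a hypothesis on $G$, unless $1-p=O(1/m)$~\cite{Hub03}.

Blanca and Gheissari~\cite{BG25} proposed that this hypothesis should concern independent edge-percolation. They call $G$ strongly supercritical if, at some $\tilde p<1$, the probability that a given vertex lies in a connected set of size between $\ell$ and $n/2$ with closed boundary is stretched-exponentially small in $\ell$. For bounded-degree graphs and $p$ close to $1$, they prove the following.
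\begin{itemize}
\item If $G$ is strongly supercritical and has stretched-exponential volume growth with a small enough exponent, then the SW and FK dynamics mix in $O(n^2\log n)$ and $O(n\log n)$ steps \cite[Theorem 1.3]{BG25}.
\item If the tail is exponential, with a rate diverging as $\tilde p\to1$, and $G$ is locally treelike with minimum degree $3$, then they mix in $O(n^{2+\epsilon})$ and $O(n^{1+\epsilon})$ steps \cite[Theorem 1.6]{BG25}.
\end{itemize}

Later work has focused on random $\Delta$-regular graphs. There the FK dynamics mixes in $n^{1+o(1)}$ steps for all $p>q/(\Delta+q-2)$ and $q>2$, by a theorem of Li~\cite{Li26}; Blanca, Gheissari, Park and Zhang~\cite{BGPZ26a} had obtained near-linear mixing in this range for $q\ge C\log\Delta$. On boxes and tori of $\Z^d$, the bound $O(n\log n)$ for the FK dynamics at large $p$ is due to Gheissari and Sinclair~\cite{GS24}.

For the SW dynamics, these results give only bounds of order at least $n^2$, through Ullrich's comparison~\cite{Ull14}. Logarithmic bounds are known at high temperatures~\cite{BCP22,BCC22,BGPZ26b}, for the Ising model in an external field~\cite{CJMYZ26}, on complete trees~\cite{BCSV23}, and in the mean-field model~\cite{GSV19}. On squares of $\Z^2$ at low temperatures, \cite{BCP22} proves the bound $O(n\log n)$ and poses $O(\log n)$ as an open problem; see also~\cite{Mar92} for the Ising case.

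\subsection{Graphs with a supercritical phase}

Write $\PP_{\tilde p}$ for independent edge-percolation on $G$ with parameter $\tilde p$, and $\mathcal C_v$ for the open cluster of $v$.

\begin{definition}\label{def:super}
Let $\tilde p,\tau\in(0,1)$. The graph $G$ is \emph{$(\tilde p,\tau)$-supercritical} if $\PP_{\tilde p}(|\mathcal C_v|\ge\tau n)\ge\tau$ for every $v\in V$.
\end{definition}

\begin{theorem}\label{thm:main}
Fix $q,\tilde p,\tau$. There are $p_0<1$ and $C<\infty$ such that, for every $(\tilde p,\tau)$-supercritical graph $G$ and every $p\in[p_0,1)$:
\begin{enumerate}
\item if $q\ge2$ is an integer, the SW dynamics has $\tmix\le C\log n$;
\item if $q\ge1$ is real, the FK dynamics has $\tmix\le Cm\log n$.
\end{enumerate}
\end{theorem}

There is no assumption on degrees, volume growth or short cycles. Both percolation hypotheses of~\cite{BG25} imply Definition~\ref{def:super} (Lemma~\ref{lem:BG}), so Theorem~\ref{thm:main} contains both of their fast-mixing theorems. The definition asks neither for a unique giant cluster nor for any tail bound. A relaxation in this direction was anticipated in \cite[Section 1.4.4]{BG25}.

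The theorem applies to boxes and tori of $\Z^d$ for $d\ge2$, and to all edge-expanders (Remark~\ref{rem:expander}). To our knowledge, part (1) is new on $\Z^d$ with $d\ge3$ and on random regular graphs. On squares of $\Z^2$ with free boundary, it answers the question of~\cite{BCP22} for $p$ close to $1$. On random regular graphs, part (2) removes the factor $n^{o(1)}$ of~\cite{Li26} for $p$ close to $1$. Our threshold $p_0$ is perturbative, and we do not reach the sharp thresholds treated in~\cite{BCP22,BGPZ26a,Li26}.

\subsection{Graphs with few minimal cutsets}

We deduce Theorem~\ref{thm:main} from a quantitative result under a more general, deterministic condition. A \emph{bond} is a minimal edge cutset: it is the edge boundary $\partial A$ of a vertex set $A$ such that $A$ and $V\setminus A$ are nonempty and both induce connected subgraphs.

\begin{definition}\label{def:peierls}
Let $K\ge1$. The graph $G$ is \emph{$K$-Peierls} if, for every $k\ge1$, each edge lies in at most $K^k$ bonds of size $k$.
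\end{definition}

An argument of Easo, Severo and Tassion~\cite{EST24} shows that $(\tilde p,\tau)$-supercritical graphs are $K$-Peierls with $K=K(\tilde p,\tau)$; see Proposition~\ref{prop:est}. The condition also holds for trees and, by duality, for plane graphs with faces of bounded size. Such graphs need not be supercritical.

\begin{theorem}\label{thm:peierls}
There are absolute constants $c,C>0$ such that the following hold for every $K$-Peierls graph.
\begin{enumerate}
\item If $q\ge2$ is an integer and $1-p\le c\,q^{-8}K^{-5}$, then the SW dynamics has
\[\tmix\le Cq^2K^{12}\log(qm)\,.\]
\item If $q\ge1$ is real and $1-p\le c/(qK^2\log(2K))$, then the FK dynamics has
\[\tmix\le C\log(2K)\,m\log m\,.\]
\end{enumerate}
\end{theorem}

Thus an inverse temperature of order $\log(qK)$ suffices. We have not optimized the exponents.

\subsection{Sharpness}

The order of the two bounds is correct graph by graph.

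\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item In the setting of Theorem~\ref{thm:peierls}(1), suppose that $G$ has maximum degree $\Delta$. Then the SW dynamics has $\tmix\ge c'\log n$ for $n\ge n_0$, where $c'>0$ and $n_0$ depend only on $p,q,\Delta$.
\item In the setting of Theorem~\ref{thm:peierls}(2), the FK dynamics has $\tmix\ge\frac14m\log m$ once $m$ exceeds an absolute constant.
\end{enumerate}
\end{theorem}

\begin{remark}
In Definition~\ref{def:super}, ``every vertex'' cannot be weakened to ``all but $o(n)$ vertices''. For an integer $q\ge3$ and any $p_0<1$, \cite[Theorem 1.8]{BG25} provides $p>p_0$ and $N$-vertex graphs $H_N$ (subdivided random regular graphs) on which both chains have mixing time $\ee^{\Omega(N)}$. Join $H_N$ by one edge to an expander with $N^2$ vertices. Restricted to $H_N$, the chains on the new graph are the chains on $H_N$, slowed down in the FK case. So they remain slow.
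\end{remark}

\subsection{Proof ideas}

\subsubsection{Blocks of closed edges}
We keep track of the closed edges. If all edges outside a set $Z$ are open, then the model factorizes over the blocks ($2$-connected components) of the graph obtained by contracting $E\setminus Z$. Two edges share a block exactly when they share a bond inside $Z$. So the blocks of a sparse random set are small, although their edges may be far apart in $G$. Working with blocks in place of balls is what removes the geometric hypotheses.

\subsubsection{The FK dynamics}
During a time window of constant length, only a sparse random set of edges can be closed, and disagreements between coupled chains stay inside its blocks. These sets are independent for non-adjacent windows, so Cauchy--Schwarz gives exponential decay. The argument is in the spirit of information percolation~\cite{LS16,GSeo20}.

\subsubsection{The SW dynamics}
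The SW dynamics is not monotone, and a large domain wall survives a step with probability $1-1/q$, whatever its size. We therefore bound entropy, using the joint spin--edge space as in~\cite{BCP22}. The usual route through spectral independence~\cite{CLV21,BCC22} needs control under all pinnings, and pinning edges closed can destroy the Peierls condition. Our proof has three steps.

First, we enlarge the closed set by sprinkling and reveal the result. This only pins edges open, and it retains a constant fraction of the entropy. This step is an instance of the field dynamics~\cite{CFYZ21}, analyzed by entropic independence and localization~\cite{AJKPV22,CE22}.

Second, we prove an inequality on a single block of size $\ell$. From a dense configuration, the chain reopens a constant fraction of the closed edges with constant probability. The reverse move is exponentially unlikely, so dense configurations dissipate entropy at a constant rate. Sparse configurations are handled crudely, at a cost $4^\ell$. This resembles the use of Lyapunov functions in~\cite{BBCG08}.

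Third, a large block whose configuration is sparse must have been created by the sprinkling. This is exponentially unlikely for every configuration, which pays for the factor $4^\ell$, as in the shattering arguments of~\cite{CLV21,BCC22}.

The closest earlier argument is the shattering--escape dichotomy of~\cite{BGPZ26b}. It also combines sprinkling with fast escape from bad configurations, and is applied there to open edges at high temperatures.

\section{Notation and preliminaries}

\subsection{The random-cluster model}
Let $F=E\setminus\omega$ be the set of closed edges, and let $\chi_e=\one\{e\in F\}$. Put $\lambda=(1-p)/p$ and $r(F)=\kappa(E\setminus F)-1$. Then $r(\emptyset)=0$, and adding an edge to $F$ increases $r$ by $0$ or $1$. For $Z\subset E$ and $t>0$, define
\[
\pi_{Z,t}(F)\ \propto\ t^{|F|}q^{r(F)}\,,\qquad F\subset Z\,.
\]
The random-cluster measure is $\pi=\pi_{E,\lambda}$. For $e\in F$ we have $\pi_{Z,t}(F)\le qt\,\pi_{Z,t}(F\setminus e)$. Consequently
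\begin{equation}\label{eq:finite-energy}
\pi_{Z,t}(U\subset F)\le(qt)^{|U|}\qquad\text{and}\qquad\pi_{Z,t}(F)\ge t^{|F|}\ee^{-qt|Z|}\,.
\end{equation}

\subsection{Blocks}
Let $G_Z$ be the multigraph with edge set $Z$ obtained by contracting $E\setminus Z$. The \emph{blocks of $Z$} are the edge sets of the blocks of $G_Z$; loops and bridges are blocks with one edge. A set is \emph{linked} if it has exactly one block.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item[(a)] The bonds of $G_Z$ are the bonds of $G$ contained in $Z$. Two distinct edges lie in the same block of $Z$ if and only if one of these bonds contains both.
\item[(b)] If $F\subset Z$, then $r(F)=\sum_Br(F\cap B)$, where $B$ runs over the blocks of $Z$.
\item[(c)] If $Y$ is a union of blocks of $Z$ and $W\subset Z\setminus Y$, then the blocks of $Y\cup W$ are the blocks of $Z$ inside $Y$ together with the blocks of $W$.
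\item[(d)] Blocks are linked, and the union of two intersecting linked sets is linked.
\end{enumerate}
\end{lemma}

\begin{proof}
We use standard facts from \cite[Chapters 2--4]{Oxl11}. The circuits of the cographic matroid of $G$ are the bonds, and $r(F)$ is the nullity of $F$ in it. Its restriction to $Z$ is the cographic matroid of $G_Z$, whose connected components are the blocks of $G_Z$. Two distinct elements of a matroid share a component exactly when they share a circuit, and a matroid is the direct sum of its components. This gives (a) and (b). Parts (c) and (d) follow from (a).
\end{proof}

\subsection{The SW dynamics}\label{subsec:sw}
Let $q\ge2$ be an integer. Orient the edges, and associate to $\sigma$ its \emph{gradient} $\varphi\in\Z_q^E$, the difference of the colors along each edge. Let $\cT(F)$ be the group of gradients supported in $F$. It has $q^{r(F)}$ elements. The Edwards--Sokal coupling takes the form
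\[
\mathbf P_{Z,t}(F,\varphi)\ \propto\ t^{|F|}\,\one\{F\subset Z,\ \varphi\in\cT(F)\}\,,
\]
and its first marginal is $\pi_{Z,t}$. We use three properties.
\begin{itemize}
\item Given $F$, the gradient $\varphi$ is uniform in $\cT(F)$. Each $\varphi(e)$ is then either zero or uniform in $\Z_q$, so
\begin{equation}\label{eq:zero}
\mathbf P_{Z,t}(\varphi(e)=0\mid F)\ge1/q\,.
\end{equation}
\item Given $\varphi$, the set $F$ is obtained from $\supp\varphi$ by adding each other edge of $Z$ independently with probability $t/(1+t)$.
\item $\mathbf P_{Z,t}$ is the product of the measures $\mathbf P_{B,t}$ over the blocks $B$ of $Z$. Indeed, the direct sum of the groups $\cT(F\cap B)$ lies in $\cT(F)$, and has the same size by Lemma~\ref{lem:blocks}(b).
\end{itemize}
The closed sets produced by the SW dynamics form a Markov chain, the \emph{edge chain}. Its kernel $P$ samples $\varphi$ given $F$, and then $F$ given $\varphi$, under $\mathbf P_{E,\lambda}$. In particular $P$ is self-adjoint and positive semidefinite on $L^2(\pi)$. Colorings and closed sets are sampled alternately, so the worst-case total-variation distances of the two chains satisfy
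\begin{equation}\label{eq:two-chains}
d_{\rm SW}(s+1)\le d_{\rm edge}(s)\,,\qquad d_{\rm edge}(s+1)\le d_{\rm SW}(s)\,.
\end{equation}

\subsection{Entropy}
For $h\ge0$, let $\Ent h=\E[h\log h]-\E h\log\E h$. This functional is convex and homogeneous in $h$. It satisfies the chain rule
\[
\Ent h=\Ent\big(\E[h\mid X]\big)+\E\Ent(h\mid X)\,,
\]
so further conditioning decreases the expected conditional entropy. By continuity, it suffices to prove our entropy inequalities for strictly positive functions.

Put $\Phi(x)=x\log x-x+1$. If $\E h=1$, then $\Ent h=\E\Phi(h)$. For $x>0$,
\begin{gather}
\frac{(x-1)^2}{2\max\{x,1\}}\le\Phi(x)\le(x-1)^2\,,\label{eq:phi1}\\
(\sqrt x-1)^2\le\Phi(x)\le\max\{9,4\log x\}(\sqrt x-1)^2\,.\label{eq:phi2}
\end{gather}
The last bound follows from \eqref{eq:phi1} when $x\le4$, and from $\Phi(x)\le x\log x$ when $x\ge4$. If $\E h=1$, then $\Var\sqrt h\le\E(\sqrt h-1)^2\le2\Var\sqrt h$. Hence, for a probability measure $\rho$ whose smallest atom is $\rho_{\min}$,
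\begin{equation}\label{eq:ent-var}
\Var_\rho\sqrt h\ \le\ \Ent_\rho h\ \le\ 2\max\{9,4\log(1/\rho_{\min})\}\Var_\rho\sqrt h\,.
\end{equation}

\section{Percolation and minimal cutsets}

In this section we relate the various hypotheses on $G$, and then count linked sets.

\subsection{Supercritical graphs have few bonds}

\begin{lemma}\label{lem:BG}
Let $\ell\ge1$ be an integer, $\tau\le1/2$ and $\tilde p\ge1-1/(8\ell)$. If $\PP_{\tilde p}(\ell\le|\mathcal C_v|<\tau n)\le3/8$ for all $v$, then $G$ is $(\tilde p,\tau)$-supercritical.
\end{lemma}

\begin{proof}
A fixed subtree containing $v$ and having $\min\{\ell,n\}$ vertices is open with probability at least $7/8$. So $|\mathcal C_v|\ge\tau n$ with probability at least $7/8-3/8\ge\tau$.
\end{proof}

Under either hypothesis of~\cite{BG25}, there is a fixed $\ell$ such that $\PP_{\tilde p}(\ell\le|\mathcal C_v|\le n/2)\le\ee^{-1}<3/8$ for all $\tilde p$ close enough to $1$. So the lemma applies with $\tau=1/2$.

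\begin{remark}\label{rem:expander}
Suppose that $|\partial A|\ge\alpha|A|$ whenever $|A|\le n/2$. As in~\cite{BS96}, explore $\mathcal C_v$ by testing the edges that leave the current cluster, one at a time. If $|\mathcal C_v|\le n/2$, then a fraction at least $\alpha/(1+\alpha)$ of the tested edges is closed. By the maximal inequality for averages of i.i.d.\ variables, this has probability at most $(1-\tilde p)(1+\alpha)/\alpha$. So $G$ is $(\tilde p,1/2)$-supercritical for some $\tilde p=\tilde p(\alpha)$, whatever its degrees.
\end{remark}

The next proof is that of Easo, Severo and Tassion~\cite{EST24} for infinite graphs. The only change is that clusters of linear size take the place of infinite ones.

\begin{proposition}\label{prop:est}
Every $(\tilde p,\tau)$-supercritical graph is $K$-Peierls with $K=(1-\tilde p)^{-1}(2/(\tilde p\tau))^{5/\tau^2}$.
\end{proposition}

\begin{proof}
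Fix an edge $uv$ and a bond $\partial A$ of size $k$ with $u\in A$ and $v\notin A$. Let $L$ be the set of vertices of $A$ incident to $\partial A$, so that $|L|\le k$. Consider percolation on the induced graph $G[A]$, and write $\leftrightarrow$ for connection there. Call a cluster \emph{heavy} if it meets $L$ or has at least $\tau n$ vertices. There are at most $k+1/\tau$ heavy clusters. A cluster that misses $L$ is also a cluster in $G$, so each vertex of $A$ is in a heavy cluster with probability at least $\tau$.

Let $x_1=u$. Suppose that $X_j=\{x_1,\dots,x_j\}$ has been chosen, and that some $x\in A$ has $\PP_{\tilde p}(x\leftrightarrow X_j)<\tau/2$. Since $G[A]$ is connected, we can choose such an $x$ next to a vertex $y\in A$ with $\PP_{\tilde p}(y\leftrightarrow X_j)\ge\tau/2$. Set $x_{j+1}=x$. By Harris' inequality,
\[
\tilde p\tau/2\le\PP_{\tilde p}(x_{j+1}\leftrightarrow X_j)<\tau/2\,.
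\]
The process stops at a set $X_J$ to which every vertex of $A$ connects with probability at least $\tau/2$.

With probability at least $\tau/2$, the vertex $x_j$ lies in a heavy cluster that contains no earlier $x_i$. So $J\tau/2\le k+1/\tau$, and hence $J\le4k/\tau^2$. By Harris' inequality again, all of $L$ is connected to $u$ in $G[A]$ with probability at least $(\tilde p\tau/2)^{J+k}\ge(\tilde p\tau/2)^{5k/\tau^2}$.

Let $\mathcal G_A$ be the event that this happens and that $\partial A$ is closed. Then $\PP_{\tilde p}(\mathcal G_A)\ge K^{-k}$. On $\mathcal G_A$ we have $L\subset\mathcal C_u\subset A$, so $V\setminus A$ is the component of $v$ in $G-\mathcal C_u$. The events $\mathcal G_A$ are therefore disjoint, and there are at most $K^k$ of them.
\end{proof}

Theorem~\ref{thm:main} follows from Proposition~\ref{prop:est} and Theorem~\ref{thm:peierls}, since $m\le n^2$. From now on, $G$ is $K$-Peierls.

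\subsection{Counting linked sets}

\begin{lemma}\label{lem:count}
Each edge lies in at most $(16K^2)^\ell$ linked sets of size $\ell$.
\end{lemma}

\begin{proof}
We may assume that $\ell\ge2$. A \emph{bond tree rooted at $e$} consists of a bond containing $e$ and, for each edge $e'$ of that bond, either nothing or a bond tree rooted at $e'$. Give it weight $(4K)^{-s}$, where $s$ is the sum of the sizes of its bonds. Let $a_d$ be the maximum over $e$ of the total weight of the trees rooted at $e$ with at most $d$ levels. Then $a_0=0$ and $a_{d+1}\le\sum_{k\ge1}4^{-k}(1+a_d)^k$. By induction, $a_d\le1$ for all $d$.

Let $U\ni e$ be linked, with $|U|=\ell$. The multigraph $G_U$ has no loop and no cut vertex, so the edges at any one of its vertices form a bond. By Lemma~\ref{lem:blocks}(a) these are bonds of $G$. Their union is $U$, and their sizes sum to $2\ell$. A spanning tree of $G_U$ arranges them into a bond tree rooted at $e$, which has weight $(4K)^{-2\ell}$ and determines $U$. There are at most $(4K)^{2\ell}$ such trees.
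\end{proof}

\section{Fast mixing of the FK dynamics}\label{sec:fk}

We run the dynamics in continuous time. Each edge has a rate-one Poisson clock, and each ring carries an independent uniform variable $\xi\in[0,1]$. When $e$ rings, it becomes closed if
\begin{equation}\label{eq:update}
\xi\le\frac{\lambda q^{\delta}}{1+\lambda q^{\delta}}\,,\qquad\text{where }\delta=r(F\cup e)-r(F\setminus e)\,,
\end{equation}
and open otherwise. Using the same rings and variables for all initial states gives a monotone coupling. Call a ring \emph{marked} if $\xi\le q(1-p)$. An unmarked ring opens its edge in every copy of the chain.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:peierls}(2)}]
Let $T=\log(32K^2)$. For small $c$ we have $q(1-p)\le1/(64K^2T)$. Let $I_j=((j-1)T,jT]$. For $j\ge2$, let $O_j$ be the set of edges that have no ring in $I_{j-1}$, or have a marked ring in $I_{j-1}\cup I_j$. Edges belong to $O_j$ independently, each with probability at most
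\[
\ee^{-T}+2Tq(1-p)\le(4K)^{-2}\,.
\]
The sets $O_j$ with $j$ even are independent, and so are those with $j$ odd.

Throughout $[(j-1)T,jT]$, the closed set of every copy lies in $O_j$. By Lemma~\ref{lem:blocks}(b), the outcome of \eqref{eq:update} at an edge of a block $B$ of $O_j$ then depends on $F$ only through $F\cap B$. So two copies that agree on $B$ at time $(j-1)T$ also agree on $B$ at time $jT$. Consequently, if two copies differ at time $JT$, there are edges $e_1,\dots,e_J$ such that $e_{j-1}$ and $e_j$ lie in a common block of $O_j$ for every $2\le j\le J$.

Let $b(e,e')$ be the probability that $e$ and $e'$ lie in a common block of $O_j$. For a fixed sequence $e_1,\dots,e_J$, the probability of the last event is at most the product of the $b(e_{j-1},e_j)$ over even $j$. It is also at most the product over odd $j$. Hence it is at most $\prod_{j=2}^Jb(e_{j-1},e_j)^{1/2}$.

We have $b(e,e)\le(4K)^{-2}$. For $e'\ne e$, Lemma~\ref{lem:blocks}(a) gives $b(e,e')\le\sum_{D}(4K)^{-2|D|}$, where $D$ runs over the bonds containing $e$ and $e'$. The square root is subadditive, so
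\[
\sum_{e'}b(e,e')^{1/2}\le\frac14+\sum_{k\ge2}(k-1)K^k(4K)^{-k}=\frac14+\frac19<\frac12\,.
\]
Summing over sequences, all copies agree at time $JT$ except with probability $m2^{-(J-1)}$. This is at most $1/8$ for $J=\lceil\log_2m\rceil+4$. With probability at least $7/8$, there are at most $8mJT$ rings by that time. The discrete-time chain, obtained by observing the process at its rings, therefore has $\tmix\le\lceil8mJT\rceil$.
\end{proof}

\section{Entropy under sprinkling}\label{sec:sprinkle}

The rest of the proof of Theorem~\ref{thm:peierls} is devoted to the following inequality.

\begin{theorem}\label{thm:entropy}
In the setting of Theorem~\ref{thm:peierls}(1), every function $f=f(F)\ge0$ satisfies, under $\mathbf P_{E,\lambda}$,
\[
\Ent f\le Cq^2K^{12}\ \E\Ent(f\mid\varphi)\,.
\]
\end{theorem}

This section carries out the first of the three steps.

\subsection{A covariance bound}
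The next lemma uses the swapping argument of van den Berg~\cite{vdB93}.

\begin{lemma}\label{lem:cov}
Let $q\ge1$, $Z\subset E$ and $0<t_e\le1/(4qK)$ for $e\in Z$. Let $\rho(F)\propto q^{r(F)}\prod_{e\in F}t_e$ for $F\subset Z$. Then $\Var_\rho(\sum_ea_e\chi_e)\le\sum_ea_e^2$ for all real $(a_e)$.
\end{lemma}

\begin{proof}
Let $F,F'$ be independent samples, with indicators $\chi,\chi'$. For distinct edges $e,e'$,
\[
2\Cov(\chi_e,\chi_{e'})=\E[(\chi_e-\chi'_e)(\chi_{e'}-\chi'_{e'})]\,.
\]
If $e\in F\cup F'$, exchange $F$ and $F'$ on the block of $F\cup F'$ that contains $e$. This involution preserves $F\cup F'$ and, by Lemma~\ref{lem:blocks}(b), the probability of the pair. It changes the sign of the integrand unless $e'$ lies in that block. So $2|\Cov(\chi_e,\chi_{e'})|$ is at most the probability that $F\cup F'$ contains a bond through $e$ and $e'$.

As in \eqref{eq:finite-energy}, a given set of $k$ edges lies in $F\cup F'$ with probability at most $(2q\max_e t_e)^k\le(2K)^{-k}$. Therefore
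\[
\sum_{e'}|\Cov(\chi_e,\chi_{e'})|\le\frac14+\frac12\sum_{k\ge2}(k-1)2^{-k}<1\,.
\]
This bounds the operator norm of the covariance matrix.
\end{proof}

\begin{lemma}\label{lem:ei}
Let $t\le1/(12qK)$, and let $\nu$ be a probability measure on subsets of $Z$. Put $x_e=\nu(e\notin F)$ and $y_e=\pi_{Z,t}(e\notin F)$. Then $\sum_{e\in Z}y_e\Phi(x_e/y_e)\le3\KL(\nu\,\|\,\pi_{Z,t})$.
\end{lemma}

\begin{proof}
Let $a_e=y_e-x_e\in[-1,1]$, and let $S=\sum_ea_e(\chi_e-\pi_{Z,t}(\chi_e))$, so that $\nu(S)=\|a\|_2^2$. For $u\in[0,1]$, the second derivative of $\log\pi_{Z,t}(\ee^{uS})$ is the variance of $S$ under the weights $t\ee^{ua_e}\le1/(4qK)$. Lemma~\ref{lem:cov} thus gives $\log\pi_{Z,t}(\ee^S)\le\|a\|_2^2/2$. By the variational formula for relative entropy,
\[
\KL(\nu\,\|\,\pi_{Z,t})\ge\nu(S)-\log\pi_{Z,t}(\ee^S)\ge\|a\|_2^2/2\,.
\]
Finally $y_e\ge11/12$ by \eqref{eq:finite-energy}, and $y_e\Phi(x_e/y_e)\le a_e^2/y_e$ by \eqref{eq:phi1}.
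\end{proof}

\subsection{Revealing a sprinkled set}
Let $(F,\varphi)\sim\mathbf P_{E,\lambda}$. Obtain $Z_s$ from $F$ by adding every other edge independently with probability $s$. The probability that $Z_s=Z$ given $(F,\varphi)$ is $s^{|Z|-|F|}(1-s)^{m-|Z|}\one\{F\subset Z\}$. Therefore
\begin{equation}\label{eq:posterior}
\text{given }Z_s=Z,\text{ the pair }(F,\varphi)\text{ has law }\mathbf P_{Z,\lambda/s}\,.
\end{equation}

\begin{proposition}\label{prop:field}
If $\theta\in(0,1)$ and $\lambda/\theta\le1/(12qK)$, then $\Ent f\le\theta^{-3}\,\E\Ent(f\mid Z_\theta)$ for every $f=f(F)\ge0$.
\end{proposition}

\begin{proof}
Assume that $f>0$ and $\pi(f)=1$, and let $\nu=f\pi$. For $s\in[\theta,1)$, let $w$ and $w^\nu$ be the laws of $Z_s$ when $F\sim\pi$ and $F\sim\nu$ respectively. Let $\nu_Z$ be the conditional law of $F$ given $Z_s=Z$ in the second case. By the chain rule,
\[
R(s):=\E\Ent(f\mid Z_s)=\sum_Zw^\nu(Z)\KL(\nu_Z\,\|\,\pi_{Z,\lambda/s})=\Ent f-\KL(w^\nu\,\|\,w)\,.
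\]
Put $x_e(Z)=\nu_Z(e\notin F)$ and $y_e(Z)=\pi_{Z,\lambda/s}(e\notin F)$. From $w(Z)=\sum_{F\subset Z}\pi(F)s^{|Z\setminus F|}(1-s)^{m-|Z|}$ we get
\begin{gather*}
w(Z)y_e(Z)=\frac{s}{1-s}\,w(Z\setminus e)\qquad(e\in Z)\,,\\
s\,\partial_sw(Z)=w(Z)\sum_{e\in Z}y_e(Z)-\sum_{e\notin Z}w(Z\cup e)y_e(Z\cup e)\,.
\end{gather*}
The same identities hold for $w^\nu$ and $x_e$. In particular, $g=w^\nu/w$ satisfies $g(Z\setminus e)=g(Z)x_e(Z)/y_e(Z)$. Summation by parts now gives
\begin{align*}
sR'(s)&=\sum_Z\big(g(Z)\,s\,\partial_sw(Z)-\log g(Z)\,s\,\partial_sw^\nu(Z)\big)\\
&=\sum_Zw^\nu(Z)\sum_{e\in Z}\Big(y_e-x_e+x_e\log\frac{x_e}{y_e}\Big)\ \le\ 3R(s)\,,
\end{align*}
where the inequality is Lemma~\ref{lem:ei}. So $s^{-3}R(s)$ is nonincreasing on $[\theta,1)$. It tends to $\Ent f$ as $s\uparrow1$.
\end{proof}

\section{Fast mixing of the SW dynamics}\label{sec:sw}

Throughout this section, $q\ge2$ is an integer and $0<t\le(100q)^{-8}$.

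\subsection{Entropy dissipation on one block}
Fix a nonempty set $B\subset E$ of size $\ell$. In this subsection, expectations are taken under $\mathbf P_{B,t}$, and the Peierls condition is not used. For a function $h\ge0$ on subsets of $B$, define
\begin{gather*}
\nabla_eh(F)=\sqrt{h(F)}-\sqrt{h(F\setminus e)}\,,\qquad\Pi_B(h)=\E\Ent(h\mid\varphi)\,,\\
\cE_B(h)=\E\Big[\one\{|F|\le\ell/2\}\sum_{e\in F}(\nabla_eh(F))^2\Big]\,.
\end{gather*}

\begin{proposition}\label{prop:block}
For an absolute constant $C_0$, we have $\Ent h\le C_0\big(q^2\,\Pi_B(h)+4^\ell\cE_B(h)\big)$.
\end{proposition}

The important point is that the coefficient of $\Pi_B$ does not depend on $\ell$. We need an approximate triangle inequality for $\Phi$.

\begin{lemma}\label{lem:triangle}
Let $x,y>0$, $N\ge1$ and $R\ge\ee^2$. If $x\le R^N$, then $\Phi(x)\le32N\,y\Phi(x/y)+32R\,\Phi(y)$.
\end{lemma}

\begin{proof}
If $x\le\ee^4$, then \eqref{eq:phi2} gives
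\[
\Phi(x)\le16(\sqrt x-1)^2\le32(\sqrt x-\sqrt y)^2+32(\sqrt y-1)^2\le32\,y\Phi(x/y)+32\,\Phi(y)\,.
\]
Now let $x>\ee^4$. If $y\le\max\{\sqrt x,x/R\}$, then $\log(x/y)\ge\max\{2,\frac1{2N}\log x\}$. Hence
\[
y\Phi(x/y)\ge\frac x2\log\frac xy\ge\frac{x\log x}{4N}\ge\frac{\Phi(x)}{4N}\,.
\]
Otherwise $y>\ee^2$, and $\Phi(x)\le x\log x\le2Ry\log y\le4R\,\Phi(y)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:block}}]
Assume that $h>0$ and $\E h=1$. Call $F$ \emph{dense} if $|F|>\sqrt t\,\ell$, and let $\cD$ be this event. By \eqref{eq:finite-energy} and Markov's inequality, its probability $a$ is at most $q\sqrt t\le1/2$. Let $\rho=\pi_{B,t}(\cdot\mid\cD^c)$.

\smallskip\noindent\emph{Step 1: decomposition.}
Let $h_0$ and $h_1$ be the conditional means of $h$ on $\cD^c$ and on $\cD$. Then
\[
\Ent h=\E[\one_\cD\Phi(h)]+(1-a)\Ent_\rho h+(1-a)\Phi(h_0)\,.
\]
We have $(1-a)(1-h_0)=a(h_1-1)$ and $h_1\le1/a$. So \eqref{eq:phi1} and Jensen's inequality give
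\[
(1-a)\Phi(h_0)\le2a^2(h_1-1)^2\le4a\,\Phi(h_1)\le4\,\E[\one_\cD\Phi(h)]\,.
\]
Thus
\begin{equation}\label{eq:decomp}
\Ent h\le5\,\E[\one_\cD\Phi(h)]+(1-a)\Ent_\rho h\,.
\end{equation}

\smallskip\noindent\emph{Step 2: dense configurations.}
Let $J=|F\setminus\supp\varphi|$, and let $\cS=\cD\cap\{J\ge|F|/(2q)\}$. We have $J\le|F|$, and $\E[J\mid F]\ge|F|/q$ by \eqref{eq:zero}. So for every dense $F$, the conditional probability of $\cS$ is at least $1/(2q)$. Therefore
\[
\E[\one_\cD\Phi(h)]\le2q\,\E[\one_\cS\Phi(h)]\,.
\]
On $\cS$ we have $J\ge1$ and $qt\ell\le|F|$. By \eqref{eq:finite-energy},
\[
h(F)\le\frac1{\pi_{B,t}(F)}\le t^{-|F|}\ee^{qt\ell}\le t^{-2|F|}\le t^{-4qJ}\,.
\]
Let $g=\E[h\mid\varphi]$. Apply Lemma~\ref{lem:triangle} on $\cS$ with $x=h$, $y=g$, $R=t^{-J/4}$ and $N=16q$. Since $\E[g\Phi(h/g)]=\Pi_B(h)$, we obtain
\[
\E[\one_\cS\Phi(h)]\le512q\,\Pi_B(h)+32\,\E\big[\Phi(g)\,\E[\one_\cS t^{-J/4}\mid\varphi]\big]\,.
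\]
Given $\varphi$, the variable $J$ is binomial, and it equals $j$ with probability at most $\binom\ell jt^j\le(\ee\ell t/j)^j$. On $\cS$ we have $\ell/J\le2q/\sqrt t$. Hence
\[
\E[\one_\cS t^{-J/4}\mid\varphi]\le\sum_{j\ge1}(2\ee q\,t^{1/4})^j\le12q\,t^{1/4}\,.
\]
Finally $\E\Phi(g)=\Ent g\le\Ent h$, and $768q^2t^{1/4}\le1/10$. We conclude that
\begin{equation}\label{eq:dense}
\E[\one_\cD\Phi(h)]\le1024q^2\,\Pi_B(h)+\tfrac1{10}\Ent h\,.
\end{equation}

\smallskip\noindent\emph{Step 3: sparse configurations.}
By \eqref{eq:finite-energy}, $\log(1/\rho_{\min})\le\sqrt t\,\ell\log(1/t)+qt\ell\le\ell$. So \eqref{eq:ent-var} gives
\[
(1-a)\Ent_\rho h\le18\ell\sum_{F\notin\cD}\pi_{B,t}(F)\big(\sqrt{h(F)}-\sqrt{h(\emptyset)}\big)^2\,.
\]
Remove the edges of $F$ one at a time. Every set along the way has at most $\ell/2$ edges and has probability at least $\pi_{B,t}(F)$. By Cauchy--Schwarz, each summand is thus at most $\ell\,\cE_B(h)$. Hence $(1-a)\Ent_\rho h\le18\ell^22^\ell\cE_B(h)$.

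Together with \eqref{eq:decomp} and \eqref{eq:dense}, this gives $\Ent h\le10240q^2\,\Pi_B(h)+36\ell^22^\ell\cE_B(h)$.
\end{proof}

We also need a crude lower bound on $\Pi_B$.

\begin{lemma}\label{lem:reverse}
We have $\Pi_B(h)\ge\frac1{2q\ell}\,\E\sum_{e\in F}(\nabla_eh(F))^2$.
\end{lemma}

\begin{proof}
Fix $e\in B$. By \eqref{eq:ent-var}, $\Pi_B(h)\ge\E\Var(\sqrt h\mid\varphi,F\setminus e)$. When $\varphi(e)=0$, the edge $e$ is closed with conditional probability $t/(1+t)\le1/2$. The right side is therefore at least
\[
\tfrac12\,\E\big[\one\{e\in F,\ \varphi(e)=0\}(\nabla_eh(F))^2\big]\ge\tfrac1{2q}\,\E\big[\one\{e\in F\}(\nabla_eh(F))^2\big]\,,
\]
by \eqref{eq:zero}. Average over $e\in B$.
\end{proof}

\subsection{Summing over blocks}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:entropy}}]
Set $\theta=2^{-17}K^{-4}$ and $t=\lambda/\theta$. If $c$ is small enough, then $t\le\min\{(100q)^{-8},1/(12qK)\}$. Write $Z=Z_\theta$. By Proposition~\ref{prop:field}, it suffices to prove that
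\begin{equation}\label{eq:goal}
\E\Ent(f\mid Z)\le C_0(q^2+8q)\,\E\Ent(f\mid\varphi)\,.
\end{equation}
By \eqref{eq:posterior}, given $Z$ the pair $(F,\varphi)$ is a product over the blocks $B$ of $Z$, with factors $\mathbf P_{B,t}$.

\smallskip\noindent\emph{Step 1: a random ordering.}
Give the blocks independent uniform labels $u_B\in[0,1]$. Let $Y_B(u)$ be the union of the blocks other than $B$ whose label is less than $u$. For $Y\subset E$, define
\[
\cA_Yf(F)=\sum_{W\subset Y}\pi_{Y,t}(W)\,f\big((F\setminus Y)\cup W\big)\,.
\]
This operator does not depend on $Z$. When $Y$ is a union of blocks of $Z$, it equals $\E[f\mid Z,F\setminus Y]$. For $W\subset B$, put
\[
h_B(W)=\cA_{Y_B(u_B)}f\big((F\setminus B)\cup W\big)\,.
\]
The chain rule, applied in the order of the labels, gives
\begin{equation}\label{eq:chain}
\E\Ent(f\mid Z)=\E\sum_B\Ent_{\pi_{B,t}}h_B\,.
\end{equation}
We claim that
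\begin{equation}\label{eq:tensor}
\Sigma:=\E\sum_B\Pi_B(h_B)\le\E\Ent(f\mid Z,\varphi)\le\E\Ent(f\mid\varphi)\,.
\end{equation}
To see the first inequality, fix $Z$ and the labels. Let $(F_i,\varphi_i)$ be the restriction of $(F,\varphi)$ to the $i$th block $B_i$, and put $g_i=\E[f\mid\varphi,F_{\ge i}]$. By the chain rule,
\[
\E\Ent(f\mid\varphi)=\sum_i\E\Ent(g_i\mid\varphi,F_{>i})\,.
\]
Here $g_i$ is a function of $(\varphi_{<i},F_{\ge i})$, and its average over $\varphi_{<i}$ is $h_{B_i}(F_i)$. The conditional law of $F_i$ in the $i$th term depends only on $\varphi_i$. By convexity of entropy, that term is at least $\E\,\Pi_{B_i}(h_{B_i})$. This proves \eqref{eq:tensor}.

In view of \eqref{eq:chain}, \eqref{eq:tensor} and Proposition~\ref{prop:block}, the bound \eqref{eq:goal} will follow from
\begin{equation}\label{eq:error}
\E\sum_B4^{|B|}\cE_B(h_B)\le8q\,\Sigma\,.
\end{equation}

\smallskip\noindent\emph{Step 2: integrating over the label.}
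For $e\in F$, let $B_e$ be the block of $Z$ containing $e$. Put $Y_e(u)=Y_{B_e}(u)$ and $\Gamma_e(F,Y)=(\nabla_e\cA_Yf(F))^2$. Define
\begin{align*}
H(u)&=\E\sum_{e\in F}4^{|B_e|}\,\one\{|F\cap B_e|\le|B_e|/2\}\,\Gamma_e(F,Y_e(u))\,,\\
\widetilde H(u)&=\E\sum_{e\in F}|B_e|^{-1}\,\Gamma_e(F,Y_e(u))\,.
\end{align*}
Each label is uniform and independent of the others. So the left side of \eqref{eq:error} equals $\int_0^1H$, and Lemma~\ref{lem:reverse} gives $\int_0^1\widetilde H\le2q\,\Sigma$.

The function $H$ is nonincreasing. Indeed, condition on $Z$, the labels and $F\cap B_e$. Increasing $u$ averages both $\cA_Yf(F)$ and $\cA_Yf(F\setminus e)$ over further independent blocks, and $(x,y)\mapsto(\sqrt x-\sqrt y)^2$ is convex. Hence $\int_0^1H\le2\int_0^{1/2}H$. To prove \eqref{eq:error}, it now suffices to show that
\begin{equation}\label{eq:map}
H(u)\le2\widetilde H(u)\qquad\text{for }0<u\le1/2\,.
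\end{equation}

\smallskip\noindent\emph{Step 3: erasing the sprinkled edges of a block.}
We prove \eqref{eq:map} separately for each fixed $F$ and $e\in F$. Given $F$, the pair $(Z,Y_e(u))$ takes the value $(Z,Y)$ with probability
\[
Q(Z,Y)=\theta^{|Z\setminus F|}(1-\theta)^{m-|Z|}\,u^{i}(1-u)^{j}\,.
\]
Here $i$ is the number of blocks of $Z$ inside $Y$, and $j$ is the number of remaining blocks other than $B_e$.

Fix a linked set $B\ni e$ of size $\ell$ with $|F\cap B|\le\ell/2$. Map each pair $(Z,Y)$ with $B_e=B$ to $(Z',Y)$, where $Z'=Z\setminus(B\setminus F)$. This map is injective, and it leaves $\Gamma_e(F,Y)$ unchanged. By Lemma~\ref{lem:blocks}(c), the blocks of $Z'$ are those of $Z$, with $B$ replaced by the blocks of $F\cap B$. So $i$ is unchanged, $j$ increases by at most $\ell$, and the block of $e$ in $Z'$ has at most $\ell$ edges. At least $\ell/2$ sprinkled edges have been erased, so
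\[
Q(Z,Y)\le(2\theta)^{\ell/2}\,2^\ell\,Q(Z',Y)\,.
\]
The contribution of $(F,e,B)$ to $H(u)$ is therefore at most $\ell\,8^\ell(2\theta)^{\ell/2}$ times the contribution of $(F,e)$ to $\widetilde H(u)$. By Lemma~\ref{lem:count}, the sum of these factors over $B$ is at most
\[
\sum_{\ell\ge1}\ell\,\big(128K^2\sqrt{2\theta}\big)^\ell=\sum_{\ell\ge1}\ell\,2^{-\ell}=2\,.
\]
This proves \eqref{eq:map}, and with it the theorem.
\end{proof}

\subsection{The mixing time}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:peierls}(1)}]
By \eqref{eq:two-chains}, we may work with the edge chain $(F_s)$. Let $\nu=f\pi$ be a probability measure. The density of $\nu P$ with respect to $\pi$ is $\E[\E[f\mid\varphi]\mid F]$. So Theorem~\ref{thm:entropy} gives
\[
\KL(\nu P\,\|\,\pi)\le\Ent\big(\E[f\mid\varphi]\big)=\Ent f-\E\Ent(f\mid\varphi)\le\Big(1-\frac1{Cq^2K^{12}}\Big)\KL(\nu\,\|\,\pi)\,.
\]
If $\lambda\ge1/(20qm)$, then \eqref{eq:finite-energy} bounds the initial relative entropy by $m(1+\log(20qm))$. The claim then follows from Pinsker's inequality.

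If $\lambda<1/(20qm)$, we argue directly. By \eqref{eq:zero}, $\E|F_{s+1}|\le(1-1/q)\E|F_s|+\lambda m$. So $\PP(F_s\ne\emptyset)\le1/10$ once $s\ge q\log(20m)$. Since $\pi(F\ne\emptyset)\le1/20$, the chain has mixed by that time.
\end{proof}

\section{Matching lower bounds}

Both proofs use a linear statistic of the closed edges, whose variance at equilibrium is controlled by Lemma~\ref{lem:cov}. Other logarithmic lower bounds based on disagreement propagation appear in~\cite{HS07,BCP22}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lower}(2)}]
Couple the discrete-time chain $(F_s)$ started from $F_0=E$ monotonically with a stationary chain $(F'_s)$, as in Section~\ref{sec:fk}. Let $s=\lfloor\frac14m\log m\rfloor$. Let $N$ be the number of edges outside $F'_0$ that are not selected in the first $s$ steps. Then $|F_s|\ge|F'_s|+N$.

Under $\pi$, the size $|F|$ has mean $\bar m\le m/4$ and variance at most $m$. So with probability $1-o(1)$, at least $m/2$ edges lie outside $F'_0$. Each is unselected with probability $(1+o(1))m^{-1/4}$, and these events are negatively correlated. By Chebyshev's inequality, $N\ge m^{3/4}/4$ with probability $1-o(1)$. The event $\{|F|\ge\bar m+m^{3/4}/8\}$ thus has probability $1-o(1)$ for $F_s$, and $o(1)$ under $\pi$.
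\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lower}(1)}]
Put $b=p^2(1-p)^\Delta/(2q)\le1/4$ and $T=\lfloor\log m/(20\log(1/b))\rfloor$. We take $m$ large. Run the edge chain from $F_0\sim\pi$, and write $\bar\chi_e=\chi_e-\pi(\chi_e)$. Define
\[
a_e=\operatorname{sign}\big(P^T\bar\chi_e(F_0)\big)\,,\qquad S=\sum_ea_e\bar\chi_e(F_T)\,,\qquad M=\E[S\mid F_0]=\sum_e|P^T\bar\chi_e(F_0)|\,.
\]

\smallskip\noindent\emph{The mean.}
Under $\mu$, given all other colors, each color at a vertex has probability at least $(1-p)^\Delta/q$. Hence
\[
\langle\bar\chi_e,P\bar\chi_e\rangle_\pi=\Var\big(\E[\chi_e\mid\varphi]\big)=p^2\Var\big(\one\{\varphi(e)\ne0\}\big)\ge b\,.
\]
Since $P$ is positive semidefinite and $|\bar\chi_e|\le1$, Jensen's inequality for the spectral measure gives $\langle\bar\chi_e,P^T\bar\chi_e\rangle_\pi\ge b^T$. Therefore $\E M\ge mb^T\ge m^{3/4}$.

\smallskip\noindent\emph{The variance.}
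For each linked set $B$, fix a spanning tree of $G_B$. An element of $\cT(B)$ is determined by its values on this tree, and these values are arbitrary. For each edge $e$ and time $s<T$, take an independent \emph{input}, consisting of a uniform element of $\Z_q$ and a Bernoulli$(1-p)$ bit. At time $s$, build $\varphi$ on each block of $F_s$ from the uniform elements on its tree. Let $F_{s+1}$ be the union of $\supp\varphi$ and the edges whose bit is $1$. This realizes the edge chain.

Resample the input at $(e,s)$, and call the resulting stationary trajectory $(F'_i)$. Put $U_s=\{e\}$. For $i\ge s$, let $U_{i+1}$ be the union of $U_i$ with all blocks of $F_i\cup F'_i$ that meet it. By Lemma~\ref{lem:blocks}(d), each $U_i$ is linked. By induction, $F_i$ and $F'_i$ agree outside $U_i$. Indeed, a block of $F_i\cup F'_i$ that misses $U_i$ is then a block of both $F_i$ and $F'_i$, so it receives the same gradient in both chains.

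Let $L=\lceil3\log_2m\rceil$. For small $c$ we have $q\lambda\le2^{-15}K^{-5}$. By \eqref{eq:finite-energy} and Lemma~\ref{lem:count}, the $\pi$-probability that some linked set $U\ni e$ has $|U|\ge L$ and $|U\cap F|\ge\frac25|U|$ is at most
\[
\sum_{\ell\ge L}(16K^2)^\ell\,2^\ell\,(q\lambda)^{2\ell/5}\le\sum_{\ell\ge L}2^{-\ell}\le2m^{-3}\,.
\]
Except with probability $4Tm^{-3}$, no such set exists for any $F_i$ or $F'_i$ with $i<T$. In that case $|U_{i+1}|\le\max\{L,5|U_i|\}$, because $U_{i+1}\setminus U_i\subset F_i\cup F'_i$. So $F_T$ and $F'_T$ differ on at most $5^TL$ edges. The Efron--Stein inequality, applied conditionally on $F_0$, now gives
\[
\E\Var(S\mid F_0)\le mT\big(25^TL^2+4T/m\big)\le m^{5/4}\,,
\]
where we used $25^T\le m^{1/8}$.

\smallskip\noindent\emph{Conclusion.}
Since $\E M^2\ge m^{3/2}$, there is an initial state $F_0$ with
\[
M^2\ge\tfrac12m^{1/4}\big(\Var(S\mid F_0)+m\big)\,.
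\]
Fix this state, and with it the signs $a_e$. Under $\pi$, the statistic $\sum_ea_e\bar\chi_e$ has mean zero and variance at most $m$. Chebyshev's inequality, applied to the event that it exceeds $M/2$, gives $d_{\rm edge}(T)\ge1-8m^{-1/4}$. By \eqref{eq:two-chains}, the SW dynamics has $\tmix\ge T$.
\end{proof}

\end{document}
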